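\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1}:}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Sum-of-Squares degree is EXPTIME-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is EXPTIME-hard to decide whether a 3-CNF formula has a Sum-of-Squares refutation of a given degree, and even to approximate the least such degree within a factor $n^{\delta}$. The same holds for Sherali--Adams degree, for polynomial calculus degree outside characteristic 2, and for resolution width.
\end{abstract}

\maketitle

\section{Introduction}

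{\em Sum-of-Squares} is a proof system that certifies unsatisfiability by a polynomial identity. Let $F$ be a CNF formula in $n$ variables. For each clause $C$, let $p_C$ be the product of factors $x$ and $1-x$ that equals 1 on the assignments falsifying $C$ and 0 on all others. A Sum-of-Squares refutation of {\em degree} $d$ is an identity
$$-1=\sum_C t_Cp_C+\sum_j s_j^2$$
between real polynomials, modulo the relations $x^2=x$, in which every summand has degree at most $d$. A {\em Sherali--Adams} refutation has the same form, with the squares replaced by nonnegative multiples of products of factors $x$ and $1-x$. A {\em polynomial calculus} refutation derives 1 from the polynomials $p_C$ and $x^2-x$ by linear combinations and multiplication by variables; its degree is the largest degree of a line. The {\em width} of a resolution refutation is the size of its largest clause. We call the least degree or width of a refutation in these systems the {\em four measures} of $F$. They are infinite when $F$ is satisfiable. We take polynomial calculus over an arbitrary fixed field of characteristic other than 2.

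Each system comes with a search procedure that works on $n^{O(d)}$ monomials or clauses. For Sum-of-Squares this is a semidefinite program, which underlies many of the strongest known algorithms in optimization; see~\cite{FKP19} for a survey. It is natural to ask whether the exponential dependence on $d$ can be avoided by some entirely different method. We therefore consider the problem
$$\mbox{\textsc{SoS}: Given a 3-CNF $F$ and an integer $d$, has $F$ a Sum-of-Squares refutation of degree $d$?}$$
This problem is coNP-hard, since for large $d$ it asks whether $F$ is unsatisfiable.

For resolution, the corresponding question was raised by Vardi. Following work of Kolaitis and Panttaja~\cite{KP03} on pebble games, Berkholz~\cite{Ber12} proved that resolution width is EXPTIME-complete and that it requires time $n^{\Omega(d)}$ for fixed $d$. De Rezende et al.~\cite{dRGNPRS21}, building on Atserias and M\"uller~\cite{AM20}, proved that automating polynomial calculus and Sherali--Adams is NP-hard; their results do not cover Sum-of-Squares. Most recently, two preprints of OpenAI~\cite{OAI26a,OAI26b} show that Weisfeiler--Leman equivalence is EXPTIME-complete and requires time $n^{\Omega(k)}$ in fixed dimension $k$. That algorithm is closely tied to Sherali--Adams relaxations of graph isomorphism~\cite{AM13}. However, these theorems concern an exact dimension, while Sum-of-Squares is known to follow Weisfeiler--Leman only up to a constant factor~\cite{AF23}. To our knowledge, the following has remained open.

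\begin{question}\label{q:main}
Is \textsc{SoS} EXPTIME-hard? Can one show, with no complexity assumption, that it has no polynomial-time algorithm?
\end{question}

We answer both parts affirmatively, with a polynomial gap.

\begin{theorem}\label{thm:main}
There is a constant $\delta>0$ for which the following task is EXPTIME-hard under polynomial-time many-one reductions. Given a 3-CNF $F$ in $n$ variables and an integer $d$, distinguish the case in which all four measures of $F$ are at most $d$ from the case in which all four exceed $dn^{\delta}$.
\end{theorem}

Since $\mathrm{P}\ne\mathrm{EXPTIME}$, none of the four measures can be approximated within $n^\delta$ in polynomial time. Sherali--Adams degree, and polynomial calculus degree over a fixed finite field of odd order, can be computed in exponential time by linear programming and linear algebra, so their decision problems are EXPTIME-complete. For \textsc{SoS} we claim only hardness. We also obtain an unconditional bound for fixed degree.

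\begin{theorem}\label{thm:fixed}
There is a constant $\varepsilon>0$ such that, for every sufficiently large $d$ and each of the four measures, no deterministic Turing machine decides in time $O(N^{\varepsilon d^{1/3}})$ whether a 3-CNF of length $N$ has measure at most $d$.
\end{theorem}

We do not know whether $d^{1/3}$ can be replaced by $d$ for Sum-of-Squares, as it can for resolution.

Our reduction resembles Kinnersley's proof~\cite{Kin15} that Cops and Robbers is EXPTIME-complete. There, a position of a Boolean formula game is stored in the locations of the cops, and each move changes one stored value. Auxiliary vertices punish the cops if their locations ever cease to encode a position. In this way a graph of polynomial size hosts a game of exponential length. We use the same formula game, with the variables of a short linear equation playing a part like that of the cops.

Kinnersley's encoding is tuned to an exact number of cops. We control Sum-of-Squares degree only up to a constant factor, so our encoding must survive a large surplus. We therefore place the variables on the graph of a polynomial that interpolates the position, and we constrain them by parity checks. The main new ingredient, Lemma~\ref{lem:decode}, says that every small set passing these checks can be decoded, linearly, into a list of legitimate positions.

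Several other ideas are borrowed. Replacing many variables by parities of a few is the hardness condensation of Razborov~\cite{Raz16} and of Berkholz and Nordstr\"om~\cite{BN23}. Versions that also reduce the number of constraints appear in~\cite{GLNS23,dRFJNP25}. The interpolation step in Lemma~\ref{lem:decode} is Sudan's~\cite{Sud97}. Section~\ref{sec:main} uses the designs of Nisan and Wigderson~\cite{NW94} and the expansion argument of Ben-Sasson and Wigderson~\cite{BW01}.

Section~\ref{sec:prelim} introduces lazy parity systems and reduces them to the four measures. Section~\ref{sec:main} reduces the formula game to lazy parity systems: the construction is in Section~\ref{sec:construction}, and its analysis, followed by the proofs of both theorems, is in Section~\ref{sec:proof}.

We identify a finite set with its characteristic vector over $\mathbb{F}_2$, so a sum of sets is their symmetric difference, and the {\em weight} $|z|$ of a vector is its cardinality. For a tuple $a$, we write $a[i\leftarrow\tau]$ for the result of replacing its $i$th entry by $\tau$.

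\section{Preliminaries}\label{sec:prelim}

A {\em parity system} $\cE$ is a finite set of linear equations over $\mathbb{F}_2$, each in at most three variables. Its 3-CNF has one clause for each equation and each assignment to that equation's variables that violates it. A {\em derivation of width $w$} is a sequence of equations, each in at most $w$ variables, in which every term is $0=0$, a member of $\cE$, or the sum of two earlier terms. It is a {\em refutation} if it ends with $0=1$. When all right-hand sides are zero we omit them, and speak of deriving a vector from a set of vectors.

It is known that this notion of width determines all four measures up to constant factors. The lower bounds are due to Buss et al.~\cite{BGIP01}, Ben-Sasson and Impagliazzo~\cite{BI10}, Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08}. We include the short proof in order to fix constants.

\begin{lemma}\label{lem:measures}
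Let $F$ be the 3-CNF of a parity system $\cE$, and let $w\ge3$.
\begin{enumerate}
\item[(a)] If $\cE$ has a refutation of width $w$, then all four measures of $F$ are at most $4w+2$.
\item[(b)] If $\cE$ has no refutation of width $4w$, then all four measures of $F$ exceed $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
A resolution refutation of width $r$ yields polynomial calculus and Sherali--Adams refutations of degree $r+1$~\cite{CEI96,DMR09}. A Sherali--Adams refutation of degree $r$ yields a Sum-of-Squares refutation of degree $2r$, because a product of factors $x$ and $1-x$ is its own square.

For (a), the clauses of a sum of two equations follow from the clauses of the summands, which involve at most $2w$ variables. By completeness of resolution, $F$ has a refutation of width $2w$.

For (b), put $h=2w$ and work modulo $x^2=x$, in the basis $\chi_T=\prod_{x\in T}(1-2x)$. For sets $T,U$ of at most $h$ variables, write $T\sim U$ if the equation $T+U=b$ has a derivation of width $2h$ for some $b$. This $b=b(T,U)$ is unique, since there is no refutation. The relation is an equivalence, and $b$ is additive along it. Let $T^*$ be a fixed smallest member of the class of $T$, and define a linear map on polynomials of degree at most $h$ by $\rho(\chi_T)=(-1)^{b(T,T^*)}\chi_{T^*}$. Then $\rho(1)=1$.

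If $\deg f<h$, then $\rho(xf)=\rho(x\rho(f))$, since adding $\{x\}$ to both $T$ and $T^*$ does not change their sum. If $C$ is a clause of the equation $A=b$, then $\rho(\chi_Ap_C)=(-1)^b\rho(p_C)$, whereas $\chi_Ap_C=-(-1)^bp_C$. Hence $\rho(p_C)=0$. Thus $\rho$ annihilates everything derivable in polynomial calculus of degree $h$, and there is no such refutation.

Over the reals, let $\lambda(f)$ be the coefficient of $\chi_\emptyset$ in $\rho(f)$. If $2\deg s\le h$, then $\lambda(s^2)$ is the sum of the squares of the coefficients of $\rho(s)$. Applying $\lambda$ to a Sum-of-Squares refutation of degree $h$ would therefore give $-1\ge0$. The other two bounds follow from the first paragraph.
\end{proof}

Our intermediate objects are exponentially large homogeneous systems in which each equation reads and changes just one cell of an address. A {\em lazy system} $\cL$ with $k$ cells over an alphabet $\Sigma$ has a finite set of {\em types}, and a variable $x(v,a)$ for every type $v$ and {\em address} $a\in\Sigma^k$. It is specified by a list of schemes and a {\em target} variable $x(v_0,a_0)$. A {\em scheme} $g$ consists of a {\em guard} $(i,\sigma)$, where $1\le i\le k$ and $\sigma\in\Sigma$, and pairs $(v_1,\tau_1),\dots,(v_m,\tau_m)$ with $m\le3$. For every address $a$ with $a_i=\sigma$, it contributes to $\cL$ the vector
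$$g(a)=\sum_{j=1}^m x(v_j,a[i\leftarrow\tau_j]).$$
We are interested in the width needed to derive the target from these vectors.

To turn a lazy system into a small parity system, we encode addresses as curves. Fix integers $k\ge3$ and $D\ge1$, and put
$$q=k(D+1)+1,\qquad W=\lfloor D^2/(30k)\rfloor .$$
Note that $q>3D$. Let $\K$ be a finite field of characteristic 2 with at least $q+k$ elements. Choose $S\subseteq\K$ of size $q$ and distinct elements $p_1,\dots,p_k\in\K\setminus S$. We call the members of $P=S\times\K$ {\em points}. For $a\in\K^k$, let $f_a$ be the polynomial of degree less than $k$ with $f_a(p_i)=a_i$ for all $i$. The {\em curve} of $a$ is
$$\Gamma_a=\{(s,f_a(s)):s\in S\}.$$
Distinct curves share fewer than $k$ points. For $e\in\K^k$, the {\em translation} $\theta_e(s,y)=(s,y+f_e(s))$ permutes $P$ and carries $\Gamma_a$ to $\Gamma_{a+e}$.

For $s\in S$, put $\omega(s)=\prod_{s'\in S\setminus\{s\}}(s-s')^{-1}$. By Lagrange interpolation, every polynomial $R$ of degree less than $q$ satisfies
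\begin{align}
\sum_{s\in S}\omega(s)R(s)&=\text{the coefficient of $s^{q-1}$ in $R$},\label{eq:top}\\
\sum_{s\in S}\frac{\omega(s)R(s)}{p-s}&=\frac{R(p)}{\prod_{s\in S}(p-s)}\qquad(p\in\K\setminus S).\label{eq:pole}
\end{align}
A set $z\subseteq P$ {\em passes} a function $Q:P\to\K$ if $\sum_{(s,y)\in z}\omega(s)Q(s,y)=0$. As $\K$ has characteristic 2, the sets passing $Q$ form a vector space over $\mathbb{F}_2$.

Give $s$ degree 1 and $y$ degree $k$, and let $\cC$ consist of the sets that pass every polynomial $Q(s,y)$ of weighted degree at most $q-2$. Translations preserve $\cC$, and by~\eqref{eq:top} it contains every curve.

For a guard $(i,\sigma)$, put $\eta=(y-\sigma)/(s-p_i)$, and give $\eta$ degree $k-1$. Let $\cC_{i,\sigma}$ consist of the sets that pass every polynomial in $s$ and $\eta$ of weighted degree at most $q-2$. Substituting $y=\sigma+(s-p_i)\eta$ does not raise weighted degree, so $\cC_{i,\sigma}\subseteq\cC$. If $a_i=\sigma$, then $\eta$ restricts on $\Gamma_a$ to a polynomial in $s$ of degree less than $k-1$, so $\Gamma_a\in\cC_{i,\sigma}$.

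Call $z\in\cC$ {\em sparse} if $|z|\le D^2/(2k)$. Define the {\em decoding} of a set $z$ by
$$\dec(z)=\{a\in\K^k:|\Gamma_a\setminus z|\le D\}.$$
Clearly $a\in\dec(z)$ if and only if $a+e\in\dec(\theta_ez)$.

\begin{lemma}\label{lem:decode}
Decoding has the following properties.
\begin{enumerate}
\item[(i)] If $z\in\cC$ is sparse, then $|\Gamma_a\cap z|\le D$ for all $a\notin\dec(z)$, and $|\dec(z)|\le|z|$.
\item[(ii)] If $z_1,\dots,z_m\in\cC$ have total weight at most $D^2/(2k)$, then $\dec(\sum_j z_j)=\sum_j\dec(z_j)$.
\item[(iii)] If $z\in\cC_{i,\sigma}$ is sparse, then $a_i=\sigma$ for all $a\in\dec(z)$.
\item[(iv)] The only nonempty member of $\cC$ contained in $\Gamma_a$ is $\Gamma_a$, and $\dec(\Gamma_a)=\{a\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z\in\cC$ be sparse. There are more than $D^2/(2k)$ monomials in $s$ and $y$ of weighted degree at most $D$. Hence some nonzero polynomial $Q$ of weighted degree at most $D$ vanishes on $z$.

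Fix an address $a$, and let $Q_a$ be what remains of $Q$ after all factors $y-f_a(s)$ are removed. Then $Q_a$ has weighted degree at most $D$ and vanishes on $z\setminus\Gamma_a$. Moreover, $R(s)=Q_a(s,f_a(s))$ is a nonzero polynomial of degree at most $D$. Let $\zeta(s)$ be 1 if $(s,f_a(s))\in z$ and 0 otherwise, and let $R'$ be the polynomial of degree less than $q$ that agrees with $\zeta R$ on $S$.

For $0\le\alpha\le q-2-D$, the set $z$ passes $s^\alpha Q_a$, so $\sum_s\omega(s)s^\alpha R'(s)=0$. If $R'$ had degree greater than $D$, then the choice $\alpha=q-1-\deg R'$ would contradict~\eqref{eq:top}. So $R'(R'-R)$ has degree at most $2D<q$. It vanishes on $S$, because $\zeta$ takes only the values 0 and 1. Therefore $R'=0$ or $R'=R$. In the first case $\zeta$ is 0 except at roots of $R$, and so $|\Gamma_a\cap z|\le D$. In the second case $\zeta$ is 1 except at roots of $R$, and so $a\in\dec(z)$. The two conclusions exclude each other, since $q>2D$.

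If $a\in\dec(z)$, then $Q(s,f_a(s))$ has at least $q-D>D$ roots, so $y-f_a(s)$ divides $Q$. Thus $|\dec(z)|\le D$. Since a nonempty decoding forces $|z|\ge q-D>D$, this proves (i).

For (ii) it suffices, by induction, to treat two sets. By (i), each of $z_1$, $z_2$ and $z_1+z_2$ is constant on $\Gamma_a$ apart from at most $D$ exceptional points, and the constant is 1 exactly when $a$ lies in its decoding. As $q>3D$, some point of $\Gamma_a$ is exceptional for none of the three. Evaluating at that point gives (ii).

For (iii), suppose that $a\in\dec(z)$ and $a_i\ne\sigma$. Then $\zeta R=R$ on $S$. Write $R=(s-p_i)^\mu R_1$, where $\mu\le D$ and $R_1(p_i)\ne0$. The function $Q_a\eta^{\mu+1}$ is a polynomial in $s$ and $\eta$ of weighted degree at most $D+(k-1)(D+1)=q-2$, so $z$ passes it. That is,
$$\sum_{s\in S}\frac{\omega(s)R_2(s)}{s-p_i}=0,\qquad\text{where } R_2=R_1\cdot(f_a-\sigma)^{\mu+1}.$$
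But $\deg R_2\le q-2$ and $R_2(p_i)=R_1(p_i)(a_i-\sigma)^{\mu+1}\ne0$, contrary to~\eqref{eq:pole}.

For (iv), let $z\in\cC$ be contained in $\Gamma_a$, and define $\zeta$ as before. Since $z$ passes $1,s,\dots,s^{q-2}$, equation~\eqref{eq:top} shows that the polynomial interpolating $\zeta$ is constant. Finally, $\dec(\Gamma_a)=\{a\}$ because $k<q-D$.
\end{proof}

We can now compress a lazy system without losing control of its width.

\begin{theorem}\label{thm:compress}
Let $\cL$ be a lazy system with $k$ cells over $\K$. In time polynomial in $q$, $|\K|$ and the length of the specification of $\cL$, one can construct a parity system $\cE$ with the following properties.
\begin{enumerate}
\item[(a)] If the target of $\cL$ has a derivation of width 3, then $\cE$ has a refutation of width $4q+1$.
\item[(b)] If $\cE$ has a refutation of width $W-q$, then the target has a derivation of width $15W$.
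\end{enumerate}
\end{theorem}
\begin{proof}
We introduce a variable $X(v,u)$ for each type $v$ and point $u$. The {\em encoding} of $x(v,a)$ is $\sum_{u\in\Gamma_a}X(v,u)$, and we extend this map linearly.

Consider a scheme $g$ with guard $(i,\sigma)$ and pairs $(v_1,\tau_1),\dots,(v_m,\tau_m)$, and write $\cC_g=\cC_{i,\sigma}$. Let $\theta_{g,j}$ be the translation by the address that has $\tau_j-\sigma$ in cell $i$ and 0 elsewhere. When $a_i=\sigma$, it carries $\Gamma_a$ to $\Gamma_{a[i\leftarrow\tau_j]}$. The space $\cC_g$ is defined by at most $q^2$ monomials in $s$ and $\eta$. Expanding these conditions in a basis of $\K$ over $\mathbb{F}_2$ gives sets $r_1,\dots,r_c\subseteq P$, with $2\le c\le q^2\log_2|\K|$, such that $z\in\cC_g$ if and only if every $|z\cap r_j|$ is even.

The gadget for $g$ has $M=m+(W+1)c$ {\em layers}. After the first $m$ layers come $W+1$ {\em blocks} of $c$ consecutive layers each. For a layer $\ell$ and a point $u$, define a term $t(g,\ell,u)$ as follows. If $\ell\le m$, it is $X(v_\ell,\theta_{g,\ell}u)$. If $\ell$ is the $j$th layer of a block, it is a new variable $Z(g,\ell)$ when $u\in r_j$, and it is 0 otherwise. Introduce further variables $Y(g,\ell,u)$ for $0<\ell<M$, put $Y(g,0,u)=Y(g,M,u)=0$, and let
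$$A(g,\ell,u)=Y(g,\ell-1,u)+t(g,\ell,u)+Y(g,\ell,u)\qquad(1\le\ell\le M,\ u\in P).$$
The system $\cE$ contains all the equations $A(g,\ell,u)=0$. It also contains $q$ {\em goal equations}: for one fixed $u_0\in\Gamma_{a_0}$ the equation $X(v_0,u_0)=1$, and for every other $u\in\Gamma_{a_0}$ the equation $X(v_0,u)=0$. The construction takes polynomial time.

\claim{1} The encoding of each vector $g(a)$ of $\cL$ has a derivation of width $4q+1$.
\smallskip

Add up the vectors $A(g,\ell,u)$ with $u\in\Gamma_a$, one at a time, finishing each layer before starting the next. The $Y$-variables telescope. Since $\Gamma_a\in\cC_g$, the variable $Z(g,\ell)$ has cancelled once layer $\ell$ is finished. Each partial sum thus has at most $3q$ variables $X$, at most $q$ variables $Y$, and at most one variable $Z$. The total is the encoding of $g(a)$.

\medskip
A vector of weight at most 3 has an encoding of weight at most $3q$. So under the hypothesis of (a), Claim~1 lets us derive the encoding of the target in width $4q+1$. Adding the goal equations one at a time gives $0=1$. This proves (a).

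For (b), we may assume that $W\ge q$. Given a set $I$ of triples $(g,\ell,u)$, let $\partial I$ be the sum of the corresponding vectors $A(g,\ell,u)$, and put $z_{g,\ell}(I)=\{u:(g,\ell,u)\in I\}$. Call $I$ {\em narrow} if $|\partial I|\le W$. Let $w_g(I)$ count the variables of the forms $Y(g,\cdot,\cdot)$ and $Z(g,\cdot)$ in $\partial I$.

\claim{2} For each narrow $I$ and each scheme $g$, there is a set $\pi_g(I)\in\cC_g$ such that $|\pi_g(I)+z_{g,\ell}(I)|\le w_g(I)$ for all $\ell$. If $|I|\le1$, then $\pi_g(I)$ can be taken empty.
\smallskip

For $0<\ell<M$, the variable $Y(g,\ell,u)$ occurs in $\partial I$ exactly when $u\in z_{g,\ell}(I)+z_{g,\ell+1}(I)$. So any two of the sets $z_{g,\ell}(I)$ differ in at most $w_g(I)$ points. As there are $W+1$ blocks, some block has no layer $\ell$ for which $Z(g,\ell)$ or a variable $Y(g,\ell,\cdot)$ occurs in $\partial I$. On the first such block, $z_{g,\ell}(I)$ is constant; let $\pi_g(I)$ be its value. The absence of the $Z$-variables says that $\pi_g(I)$ meets each $r_j$ evenly, so $\pi_g(I)\in\cC_g$. If $|I|\le1$, this value is empty, because a block has at least two layers.

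\medskip
For narrow $I$ and a type $v$, put
$$N_v(I)=\sum_{g,j}\theta_{g,j}\,\pi_g(I),$$
where the sum is over those $g$ and $j$ for which the $j$th pair of $g$ has type $v$. Then $N_v(I)\in\cC$.

\claim{3} If $I$ is narrow, then $\sum_v|N_v(I)|\le3W$.
\smallskip

Replacing $\pi_g(I)$ by $z_{g,j}(I)$ in the definition of $N_v(I)$ gives exactly the set of points $u$ with $X(v,u)\in\partial I$. Each scheme has at most three pairs. By Claim~2, $\sum_v|N_v(I)|$ is therefore at most the number of $X$-variables in $\partial I$ plus $3\sum_gw_g(I)$. This is at most $3W$.

\medskip
We now associate with each narrow $I$ a vector in the variables of $\cL$, namely
$$\Psi(I)=\sum_v\ \sum_{a\in\dec(N_v(I))}x(v,a).$$
By Claim~3 and Lemma~\ref{lem:decode}(i), its weight is at most $3W$. If $|I|\le1$, then $\Psi(I)=0$.

\claim{4} Suppose that $I$, $I'$ and $I+I'$ are narrow. If $\Psi(I)$ and $\Psi(I')$ have derivations of width $15W$ from $\cL$, then so does $\Psi(I+I')$.
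\smallskip

Put $\xi_g=\pi_g(I)+\pi_g(I')+\pi_g(I+I')$, which lies in $\cC_g$. The sets $z_{g,1}(I)$, $z_{g,1}(I')$ and $z_{g,1}(I+I')$ sum to zero, so Claim~2 gives $\sum_g|\xi_g|\le3W$. For each type $v$, with the same range of summation as before,
$$N_v(I+I')=N_v(I)+N_v(I')+\sum_{g,j}\theta_{g,j}\,\xi_g .$$
The sets on the right lie in $\cC$ and have total weight at most $3W+3W+9W\le D^2/(2k)$. By Lemma~\ref{lem:decode}(ii), we may decode term by term. By Lemma~\ref{lem:decode}(iii), every $a\in\dec(\xi_g)$ satisfies the guard of $g$. Since decoding commutes with translations, we obtain
$$\Psi(I+I')=\Psi(I)+\Psi(I')+\sum_g\ \sum_{a\in\dec(\xi_g)}g(a).$$
By Lemma~\ref{lem:decode}(i), the double sum consists of at most $3W$ vectors of $\cL$. Adding them one at a time to $\Psi(I)+\Psi(I')$ never produces weight above $15W$.

\medskip
Now take a refutation of $\cE$ of width $W-q$. Attach a set $I$ to each line: a singleton to an equation $A(g,\ell,u)=0$, the empty set to a goal equation or to $0=0$, and the sum of the two attached sets to a sum. Each line is then the equation $\partial I=0$ plus some goal equations, so every attached set is narrow. By Claim~4 and induction, each $\Psi(I)$ has a derivation of width $15W$.

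For the last line, $\partial I$ consists of variables $X(v_0,u)$ with $u\in\Gamma_{a_0}$, and it includes $X(v_0,u_0)$. All $w_g(I)$ vanish, so $N_v(I)=\{u:X(v,u)\in\partial I\}$ for every $v$. Thus $N_v(I)$ is empty for $v\ne v_0$, while $N_{v_0}(I)$ is a nonempty member of $\cC$ inside $\Gamma_{a_0}$. By Lemma~\ref{lem:decode}(iv), $\Psi(I)=x(v_0,a_0)$. This proves (b).
\end{proof}

\section{Proof of the main result}\label{sec:main}

It remains to show that the width of a lazy system is hard to approximate. As in~\cite{Kin15}, we start from the {\em Alternating Boolean Formula} game, \textsc{ABF}. An instance is a CNF formula $\varphi$, a partition of its variables between players A and B, and an initial assignment. Beginning with A, the players take turns, and on each turn a player either flips one of his own variables or passes. Player A wins if $\varphi$ is true at some moment. Stockmeyer and Chandra~\cite{SC79} proved that deciding whether A can force a win is EXPTIME-complete.

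\subsection{Construction}\label{sec:construction}

We first break the game into steps that look at one cell each. A {\em rule game} with $k$ cells over $\Sigma$ has finitely many {\em states}, and its {\em positions} are the pairs $(h,a)$ with $h$ a state and $a\in\Sigma^k$. A {\em rule} $\rho$ consists of a state $h$, a guard $(i,\sigma)$, and at most two pairs $(h_t,\tau_t)$. It {\em applies} at $a$ if $a_i=\sigma$. Its {\em conclusion} there is $(h,a)$, and its {\em premises} are the positions $(h_t,a[i\leftarrow\tau_t])$. The {\em winning} positions form the least set that contains the conclusion of a rule whenever it contains all the premises. One position $(h_0,a_0)$ is designated as the start. Adding unused symbols to $\Sigma$ does not affect whether the start is winning.

Given an instance of \textsc{ABF}, we use one cell for each variable. Suppose that $\varphi$ has $\ell$ clauses and that B owns $y_1,\dots,y_m$. Write $a^x$ for the assignment $a$ with $x$ flipped. Table~\ref{tab:rules} lists the states. Each alternative in it is expressed by at most two rules, one for each relevant value of the cell concerned (cell 1 if none is mentioned).

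\begin{table}[ht]
\centering
\begin{tabular}{|l|l|}
\hline
{\bf State} & {\bf Is winning at $a$ when}\\
\hline\hline
$C_j$, $1\le j\le\ell$ & some literal of the $j$th clause is true under $a$\\
$T_0$ & always\\
$T_j$, $1\le j\le\ell$ & $T_{j-1}$ and $C_j$ are winning at $a$\\
$A$ & $T_\ell$ is winning at $a$, or $B$ is winning at $a$,\\
 & or $B$ is winning at $a^x$ for a variable $x$ of A\\
$B$ & $T_\ell$ is winning at $a$, or $B_m$ is winning at $a$\\
$B_0$ & $A$ is winning at $a$\\
$B_j$, $1\le j\le m$ & $B_{j-1}$ is winning at $a$ and $A$ is winning at $a^{y_j}$\\
\hline
\end{tabular}
\medskip
\caption{The rule game for an instance of \textsc{ABF}.}\label{tab:rules}
\end{table}

The state $T_\ell$ is winning exactly where $\varphi$ is true. The rows for $A$ and $B$ are then the usual inductive description of the positions from which A can force a win, with A or B to move. We start in state $A$ at the initial assignment. The number of rules is linear in the size of the instance.

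Next we convert an arbitrary rule game into a lazy system. We want the variables at a position to be provably zero just when that position is winning. The difficulty is that a linear equation can be used in either direction, while a rule may only be used from premises to conclusion. So we give each position many variables, and equate each variable of a conclusion to a long sum of variables of the premises. These sums will be nearly disjoint, which prevents a narrow derivation from running backward.

Suppose that the game has $R$ rules, and let $w\ge1$ be given. Let $\Delta$ be the least power of 2 with $\Delta\ge\max\{2R,128w\}$, and let $J=\mathbb{F}_\Delta^2$. There are at most $2R\Delta^2\le\Delta^3$ {\em labels} $(\rho,t,j)$, where $\rho$ is a rule, $t\in\{1,2\}$ and $j\in J$. Assign to them distinct polynomials of degree at most 2 over $\mathbb{F}_\Delta$, and let $\Lambda(\rho,t,j)\subseteq J$ be the graph of the assigned polynomial. These sets have $\Delta$ elements each, and any two share at most two.

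For each state $h$ and $j\in J$ we create a type $(h,j)$, and we say that the variable $x((h,j),a)$ lies {\em at} the position $(h,a)$. When a rule $\rho$ applies at $a$, put
$$E(\rho,a,j)=\sum_t\ \sum_{j'\in\Lambda(\rho,t,j)}x((h_t,j'),a[i\leftarrow\tau_t])\ +\ x((h,j),a).$$
We call the $\Delta$ terms belonging to one value of $t$ a {\em group}, and the final term the {\em head}.

List the terms as $e_1,\dots,e_b$, with the head last and in an order that does not depend on $a$. Here $b\le2\Delta+1$. For $0<l<b$, create a type $(\rho,j,l)$ and write $c_l=x((\rho,j,l),a)$. Put $c_0=c_b=0$. The lazy system $\cL$ consists of the {\em links}
$$c_{l-1}+e_l+c_l\qquad(1\le l\le b).$$
For fixed $\rho$, $j$ and $l$, these links form one scheme, whose guard is that of $\rho$. So $\cL$ has at most $3R\Delta^3$ schemes. Its target is $x((h_0,j_0),a_0)$, for an arbitrary $j_0\in J$.

\subsection{Reduction}\label{sec:proof}

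We first analyze $\cL$, and then combine the result with Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:game}
If the start of the rule game is winning, then the target of $\cL$ has a derivation of width 3. Otherwise it has no derivation of width $w$.
\end{theorem}
\begin{proof}
The first assertion is a special case of the following claim.

\claim{1} Every variable at a winning position has a derivation of width 3.
\smallskip

We use induction on the definition of winning. Suppose that $\rho$ applies at $a$ and that all variables at its premises have been derived. For any $j\in J$, the terms $e_1,\dots,e_{b-1}$ of $E(\rho,a,j)$ are then available. Going through the links in order, we derive $c_1,\dots,c_{b-1}$ and finally the head $e_b$.

\medskip
Now suppose that the start is not winning. Define a linear map $\psi$ as follows. It sends the variables at winning positions to 0 and fixes the variables at all other positions. It sends each $c_l$ to $\psi(e_1+\dots+e_l)$, and it sends any remaining variable, which occurs in no link, to 0. Then $\psi$ multiplies weights by at most $2\Delta$. It sends the last link of $E(\rho,a,j)$ to $\psi(E(\rho,a,j))$ and the other links to 0.

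Call a triple $(\rho,a,j)$ {\em live} if $\rho$ applies at $a$ and has a premise there that is not winning. If all the premises are winning, then so is the conclusion, and $\psi(E(\rho,a,j))=0$.

\claim{2} If $1\le r\le\Delta/8$, then the sum of $\psi(E(\rho,a,j))$ over any $r$ distinct live triples has weight at least $r\Delta/4$.
\smallskip

These triples have at most $2r$ groups in all. Two different groups that share a variable lie at the same position, and so they have different labels. Indeed, the label and the position determine the triple, since $a$ is recovered by resetting the guarded cell to $\sigma$. Hence two groups share at most two variables.

For each triple, choose a group at a position that is not winning. At least $\Delta-4r\ge\Delta/2$ of its variables lie in no other group, and $\psi$ fixes them. The heads cancel at most $r$ of these variables in total. At least $r\Delta/2-r\ge r\Delta/4$ remain.

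\medskip
Suppose that the target has a derivation of width $w$, and apply $\psi$ to every line. Each resulting vector has weight at most $2\Delta w\le\Delta^2/64$, and is a sum of vectors $\psi(E(\rho,a,j))$ over some set of live triples. Let its {\em cost} be the least size of such a set. Cost is subadditive, and the image of a link has cost at most 1.

The last vector is the target itself, of weight 1, so by Claim~2 its cost exceeds $\Delta/8$. Consider the first vector whose cost exceeds $\Delta/16$. It is the sum of two earlier vectors, so its cost is at most $\Delta/8$. By Claim~2 its weight exceeds $\Delta^2/64$, a contradiction.
\end{proof}

We now assemble the pieces. Take a rule game with $k\ge3$ cells and $R$ rules over $\Sigma$, and an integer $D$ with $W\ge q+12$. Enlarge $\Sigma$ to the smallest field $\K$ of characteristic 2 having at least $\max\{|\Sigma|,q+k\}$ elements. Apply Theorem~\ref{thm:game} with $w=15W$, then Theorem~\ref{thm:compress}, and then Lemma~\ref{lem:measures}. In time polynomial in $R$, $|\Sigma|$, $k$ and $D$, with an absolute exponent, we obtain a 3-CNF $F$ such that
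\begin{equation}\label{eq:gap}
\begin{aligned}
&\text{if the start is winning, then all four measures of $F$ are at most $16q+6$;}\\
&\text{otherwise, all four measures of $F$ exceed $\lfloor(W-q)/4\rfloor$.}
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take an instance of \textsc{ABF} of size $N$. By padding, we may assume that $N$ is large and that its rule game has $3\le k\le N$ cells. Put $D=N^4$ and $d=16q+6$. Then $d=O(kD)$, while $W-q=\Omega(D^2/k)$. The ratio of the two bounds in~\eqref{eq:gap} is thus $\Omega(D/k^2)=\Omega(N^2)$, which exceeds $N$. The formula $F$ is built in polynomial time and has $n\le N^C$ variables, for an absolute constant $C$. We may take $\delta=1/C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Put $k=\lfloor d^{1/3}/100\rfloor$ and $D=\lfloor d/(40k)\rfloor$. For large $d$ we have $16q+6\le d$ and $W\ge20d$. By~\eqref{eq:gap}, each measure of $F$ is then at most $d$ if and only if the start is winning.

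Let $\kappa=\lfloor k/2\rfloor$. By the time hierarchy theorem and the quadratic simulation of many tapes by one, there is a language $L$ with two properties. A one-tape machine decides it in fewer than $\nu^\kappa$ steps on all sufficiently long inputs, where $\nu$ is the input length. No multitape machine decides it in time $O(\nu^{\kappa/4})$. We may assume that the one-tape machine halts on its leftmost square and then stays there.

We express its computation by the standard alternating simulation~\cite{CKS81}. The alphabet is $\{0,\dots,\nu-1\}$, and $2\kappa$ cells hold the digits of a time $t$ and a tape square $j$. For each possible entry $\gamma$ of the computation tableau there is a state, which is to be winning exactly when entry $(t,j)$ equals $\gamma$. For $t>0$, this holds when the neighbouring entries at time $t-1$ take values that produce $\gamma$. For $t=0$, it is checked against the input. Testing, incrementing and decrementing the two counters can be done one digit at a time, using auxiliary states. The start asserts that the leftmost entry at time $\nu^\kappa-1$ is accepting. This rule game has $O(\nu)$ rules, with a constant depending only on $d$, and its start is winning if and only if the input lies in $L$.

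The formula $F$ is therefore built in time $O(\nu^C)$, where $C$ is absolute. An algorithm as in the theorem would decide $L$ in time $O(\nu^C+\nu^{C\varepsilon d^{1/3}})$. For a small enough absolute $\varepsilon$ and all large $d$, this is $O(\nu^{\kappa/4})$, a contradiction.
\end{proof}

\end{document}
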